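# An algebraic proof of the geometric Bombieri–Lang conjecture for ramified covers of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short algebraic proof of the theorem of Xie and Yuan on rational points of varieties finite over traceless abelian varieties over function fields. Entire curves and Nevanlinna theory are replaced by a dimension count: most algebraic integral curves of a vector field meet a given subset of codimension two in few points.

## 1. Introduction

For a projective variety $X$ over a field $K$, let $\mathrm{Sp}(X)$ be the Zariski closure of the union of the images of all non-constant rational maps from abelian varieties over $\overline K$ to $X_{\overline K}$.

**Theorem A** (Xie–Yuan [XY2]). *Let $K$ be a finitely generated extension of a field $k$ of characteristic $0$. Let $X$ be a projective variety over $K$ with a finite morphism to an abelian variety $A$ whose $\overline K/\overline k$-trace is $0$. Then $(X\setminus \mathrm{Sp}(X))(K')$ is finite for every finite extension $K'/K$.*

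**Previous work.** Subvarieties of abelian varieties were treated by Raynaud [R], Buium [B1] and Hrushovski [H]. The case $\mathrm{Sp}(X)=\emptyset$ is due to Xie and Yuan [XY1], and Bartsch and Javanpeykar [BJ] reproved it by Parshin's method. Gao [G1] extended the result of [XY2] to arbitrary trace, where the conclusion becomes boundedness of heights. He later proved related GCD and abc inequalities [G2]. See [X] for a survey.

The two proofs of the full theorem known to me, [XY2] and [G1], are analytic. They use Betti maps to rescale sections into linear entire curves, and they depend on Nevanlinna theory. In [XY2] this enters through Yamanoi's theorem [Y2] on entire curves in varieties of maximal Albanese dimension.

**What is new.** The contribution of this paper is the proof. It uses no Betti maps, partial heights, Brody lemma, Nevanlinna theory or specialization of special sets, and it does not assume the Mordell–Lang theorem. We prove the following case of Vojta's inequality directly.

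**Theorem B.** *Let $K$ be the function field of a curve over an algebraically closed field of characteristic $0$. Let $X/K$ be smooth, projective and geometrically integral, of dimension $d\ge1$. Let $f:X\to A$ be a morphism to an abelian variety, generically finite onto its image. Let $h\ge1$ be a height on $X$ attached to an ample line bundle. For every $\varepsilon>0$,*
$$h_{K_X}(x)\le\varepsilon h(x)+O(1)$$
*for all $x\in X(K)$ outside a proper closed subset.*

There is no hypothesis on the trace, so Gao's boundedness theorem over function fields of curves also follows (§5).

**Outline.** The height $h_{K_X}(x)$ is the height of the tangent plane $df(T_xX)$ plus the intersection number of the section $x$ with the ramification locus. All points of $A(K)$ lift to integral curves of a single vector field (§2). This bounds the local intersection multiplicities (Lemma 2) and the height of the tangent plane (Lemma 3). Finally, ramification forces the integral curve through a fixed subset of codimension two, which happens at most $\varepsilon h(x)$ times (Lemma 4).

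**Results used.** We use standard facts on heights, jets, Néron models, algebraic groups and resolution of singularities. We also use two classical theorems, on which [XY2] relies as well.

- **Lang–Néron** ([L, Ch. 6], [C]). Let $K/k$ be finitely generated with $k$ algebraically closed, and let $\mathrm{Tr}$ be the $K/k$-trace of an abelian variety $A/K$. Then $A(K)/\mathrm{Tr}(k)$ is finitely generated. Every subset of $A(K)$ of bounded height, with respect to a projective embedding of $A$ and a polarized normal projective model of $K/k$, has finite image in this quotient.
- **Kawamata** [K, Thm. 13]. Let $Z$ be a variety finite over an abelian variety, over an algebraically closed field of characteristic $0$. If $Z$ is not of general type, then a finite étale cover of its normalization is the product of a positive-dimensional abelian variety with another variety. (The statement over $\mathbb C$ implies the general one by spreading out.)

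**Sources of ideas.** Lemma 1 is a form of Buium's finite-dimensionality principle [B1], and Lemma 2 goes back to [BV] and [B2]. Lemma 3 is in the spirit of Pillay and Ziegler [PZ]. Converting ramification into tangency is an idea used in [Y2], [CZ] and [G1]. Lemma 4 uses the auxiliary polynomial of transcendence theory, and plays the role of Yamanoi's codimension-two estimate [Y1]. All four lemmas are proved here.

## 2. Rational points as integral curves

In §§2–4, $k$ is algebraically closed of characteristic $0$, and $K=k(B)$ for a smooth projective curve $B$. Fix a nonzero $k$-derivation $\partial$ of $K$. Its kernel is $k$. For $a\in K$, let $\deg a$ be the number of poles of $a$, counted with multiplicity. Then
$$\deg(a+a'),\ \deg(aa'),\ \deg(a/a')\le\deg a+\deg a',\qquad \deg\partial a\le2\deg a+O(1).\tag{1}$$

Let $\mathcal A\to B$ be the Néron model of $A$. It is a smooth commutative group scheme of finite type with $\mathcal A(B)=A(K)$. Let $J_n\to B$ be the scheme of $n$-jets of sections of $\mathcal A$, that is, the Weil restriction along the $n$-th infinitesimal neighbourhood of the diagonal of $B\times B$ [BLR, §7.6]. We recall its basic properties.

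- $J_n$ is a commutative group scheme, and $J_0=\mathcal A$. The projection $J_{n+1}\to J_n$ is affine, and its kernel is a vector bundle. Taking jets gives a homomorphism $j_n:A(K)\to J_n(B)$.
- The fibre over a closed point $b$ parametrizes $\mathcal A(\mathcal O_b/\mathfrak m_b^{n+1})$. The jets lying in a given closed subscheme of $\mathcal A$ form a closed subset.
- If an affine open $U\subset A$ has equations $F(z)=0$, its preimage in the generic fibre of $J_n$ has equations $F=\delta F=\dots=\delta^nF=0$ in variables $z,z',\dots,z^{(n)}$. Here $\delta$ is the derivation extending $\partial$ with $\delta z^{(i)}=z^{(i+1)}$. In these coordinates, $j_ns=(s,\partial s,\dots,\partial^ns)$.

**Lemma 1.** *Let $b$ be a closed or generic point of $B$. Let $G_n$ be the Zariski closure of $\{j_ns(b):s\in A(K)\}$ in the fibre of $J_n$ over $b$. Then $G_{n+1}\to G_n$ is an isomorphism for all large $n$.*

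*Proof.* We may work over an algebraic closure of the residue field of $b$. The maps $G_{n+1}\to G_n$ are surjective homomorphisms of commutative algebraic groups. Their kernels are unipotent, hence vector groups. So it suffices to bound the dimension of the vector group $U_n=\ker(G_n\to G_0)$. There is an exact sequence of vector spaces
$$\mathrm{Hom}(G_n,\mathbb G_a)\to\mathrm{Hom}(U_n,\mathbb G_a)\to\mathrm{Ext}^1(G_0,\mathbb G_a),$$
whose middle term has dimension $\dim U_n$.

The right term is finite-dimensional. Indeed, $G_0$ is an iterated extension of finite groups, copies of $\mathbb G_a$ and $\mathbb G_m$, and an abelian variety. The functor $\mathrm{Ext}^1(-,\mathbb G_a)$ vanishes on the first three and is $H^1(-,\mathcal O)$ on the last [S, Ch. VII].

An element of the left term is determined by its values on $A(K)$. It kills $\mathrm{Tr}(k)$, where it is given by a morphism from an abelian variety to $\mathbb G_a$. So the left term has dimension at most the rank of $A(K)/\mathrm{Tr}(k)$. ∎

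Apply the lemma at the generic point. Write $G=G_n$ for a fixed large $n$, let $p:G\to A$ be the projection, and put $\tilde s=j_ns$. The points $\tilde s$ form a dense subgroup of $G$.

If a function $u$ vanishes at all the $j_ns$ in its domain, then $\delta u$ vanishes at the corresponding $j_{n+1}s$. Since $G_{n+1}=G_n$, it follows that $\delta$ induces a derivation of $\mathcal O_G$ extending $\partial$, with
$$(\delta u)(\tilde s)=\partial\big(u(\tilde s)\big).\tag{2}$$
By density, (2) determines $\delta$, so the definitions on different charts agree.

Fix bases of $\mathrm{Lie}\,G$ and $\mathrm{Lie}\,A$, viewed as invariant vector fields. Choose a dense affine open $S\subset B$ so small that:

- $\partial$ is a nowhere vanishing vector field on $S$;
- the closure $\mathcal G$ of $G$ in $J_n|_S$ is smooth over $S$, and $\delta$ is a regular vector field on $\mathcal G$;
- the chosen bases trivialize the relative tangent bundles of $\mathcal G$ and $\mathcal A$ over $S$.

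The map $p:\mathcal G\to\mathcal A_S$ is affine, and every $\tilde s$ extends to a section $S\to\mathcal G$.

An *integral curve* of a vector field $\delta$ is a morphism $\gamma$, defined on a dense open subset of $S$, such that $\partial(u\circ\gamma)=(\delta u)\circ\gamma$ for all local functions $u$. By (2), every $\tilde s$ is an integral curve. For any integral curve, Taylor's formula gives
$$\mathrm{ord}_b(u\circ\gamma)\ge m\iff u,\delta u,\dots,\delta^{m-1}u\text{ vanish at }\gamma(b).\tag{3}$$
In particular, an integral curve that meets a closed subset with $\delta$-stable ideal is contained in it.

## 3. Three estimates

For a closed subscheme $\mathcal D$ of a $B$-scheme and a section $s$, let $\mathrm{ord}_b(s,\mathcal D)$ be the order at $b$ of the pulled-back ideal of $\mathcal D$.

**Lemma 2.** *For each closed subscheme $\mathcal D\subset\mathcal A$ there is a constant $M$ such that $\mathrm{ord}_b(s,\mathcal D)\le M$ for all $b\in B(k)$ and all $s\in A(K)\setminus\mathcal D(K)$.*

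*Proof.* Let $I$ be the ideal of $p^{-1}\mathcal D$ in $\mathcal G$. The increasing chain of ideals $I_m=(I,\delta I,\dots,\delta^mI)$ is constant from some index $M$ on. Suppose $b\in S$ and $\mathrm{ord}_b(s,\mathcal D)>M$. By (3), $I_M$ vanishes at $\tilde s(b)$, hence so does every $I_m$. By (3) again the order is infinite, so $s\in\mathcal D(K)$.

Now let $b$ be one of the finitely many points outside $S$. Apply Lemma 1 at $b$, and identify the groups $G_n$ for large $n$. The loci of jets lying in $\mathcal D$ form a decreasing chain of closed subsets of this one group, and the chain is constant from some index $M_b$ on. Again, $\mathrm{ord}_b(s,\mathcal D)>M_b$ forces the order to be infinite. ∎

**Lemma 3.** *Let $W\subset G$ be a closed subvariety in which points of the form $\tilde s$ are dense. For every $\tilde s\in W$, the subspace $T_{\tilde s}W\subset\mathrm{Lie}\,G$ has a basis whose coordinates have degree bounded independently of $s$.*

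*Proof.* By (2) and density, $\delta$ commutes with translation by each $\tilde s$. So for $v\in\mathrm{Lie}\,G$, the $K$-linear derivation $\nabla v=[\delta,v]$ is invariant under a dense subgroup, and lies in $\mathrm{Lie}\,G$. Thus $\nabla$ is a connection on $\mathrm{Lie}\,G$: we have $\nabla(av)=(\partial a)v+a\nabla v$ for $a\in K$.

By (2), $\delta$ preserves the ideal of $W$. If $u$ is in this ideal and $v\in T_{\tilde s}W$, then
$$([\delta,v]u)(\tilde s)=\partial\big((vu)(\tilde s)\big)-(v\delta u)(\tilde s)=0.$$
So $T_{\tilde s}W$ is $\nabla$-stable, and its determinant is a $\nabla$-stable line in the exterior algebra of $\mathrm{Lie}\,G$.

In this exterior algebra, fix a maximal linearly independent family of vectors $\xi_i$ that span stable lines, say $\nabla\xi_i=c_i\xi_i$. Any stable line is spanned by a vector $\sum a_i\xi_i$ with some $a_j=1$. Stability gives
$$\partial a_i=(c_j-c_i)a_i.$$
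There are finitely many such equations, and two nonzero solutions of one of them have constant ratio. So $\deg a_i$ is bounded.

Hence $T_{\tilde s}W$ has Plücker coordinates of bounded degree. The entries of its reduced echelon basis are, up to sign, ratios of these. ∎

The next lemma takes the place of the analytic part of the earlier proofs.

**Lemma 4.** *Let $V\subset\mathbb A^N_k$ be an affine variety of dimension $e$ with a vector field $\delta$. Let $Z\subset V$ be closed of codimension at least $2$, and let $L\ge1$ be an integer. There is a nonzero $P\in k[V]$ such that every integral curve $\gamma=(\gamma_1,\dots,\gamma_N)$ with $P\circ\gamma\ne0$ satisfies*
$$\#\gamma^{-1}(Z)\le\frac1L\sum_i\deg\gamma_i.$$

*Proof.* We may assume $Z\neq\emptyset$. Polynomials of degree at most $m$ span a space of dimension at least $m^e/e!$ in $k[V]$, and of dimension $O(m^{e-2})$ in $k[Z]$. The derivation $\delta$ raises degrees by at most a constant $c\ge0$. For $P$ of degree at most $m$, the requirements
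$$\delta^jP|_Z=0\qquad(0\le j<Lm)$$
therefore impose at most $Lm\cdot O\big((m+cLm)^{e-2}\big)=O_L(m^{e-1})$ linear conditions. For large $m$ they have a nonzero solution $P\in k[V]$.

By (3), $P\circ\gamma$ vanishes to order at least $Lm$ at each point of $\gamma^{-1}(Z)$. It has at most $m\sum_i\deg\gamma_i$ poles on $B$. If it is nonzero, it has as many zeros as poles, and the inequality follows. ∎

## 4. Proof of Theorem B

Throughout, $s=f(x)$, and constants do not depend on $x$.

### Step 1. Decomposing the height

Write $K_X$ as a difference of very ample divisors, which embed $X$ in $\mathbb P^{a}$ and $\mathbb P^{a'}$. Let $\mathcal X$ be the closure of $X$ in $\mathbb P^a\times\mathbb P^{a'}\times\mathcal A$. Then $f$ extends to $\mathcal X\to\mathcal A$, every $x\in X(K)$ extends to a section over $B$, and $\mathcal L=\mathcal O(1,-1)$ extends $K_X$.

Let $\sigma_i\in H^0(X,K_X)$ be the pull-backs of a basis of the invariant $d$-forms on $A$. They are not all zero. After twisting $\mathcal L$ by a divisor from $B$, they extend to sections of $\mathcal L$. Let $\mathcal R\subset\mathcal X$ be their common zero scheme.

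Shrink $S$ so that $\mathcal X_S$ is smooth over $S$, and $\mathcal R_S$ is the locus where $df$ has rank less than $d$ on the relative tangent bundle. For $x\notin\mathcal R(K)$,
$$h_{K_X}(x)+O(1)=\deg x^*\mathcal L=h_{\mathbb P}\big([\sigma_i(x)]_i\big)+\sum_{b\in B(k)}\mathrm{ord}_b(x,\mathcal R),$$
where $h_{\mathbb P}$ is the standard projective height. The point $[\sigma_i(x)]_i$ is the Plücker point of $df(T_xX)\subset\mathrm{Lie}\,A$.

Let $\mathcal D\subset\mathcal A$ be the scheme-theoretic image of $\mathcal R$. Then $\mathrm{ord}_b(x,\mathcal R)\le\mathrm{ord}_b(s,\mathcal D)$, and $\dim\mathcal D_K<d$. By Lemma 2, outside the proper closed subset $f^{-1}(\mathcal D_K)$ we have
$$h_{K_X}(x)\le h_{\mathbb P}\big(df(T_xX)\big)+M\cdot\#\{b:x(b)\in\mathcal R\}+O(1).\tag{4}$$

### Step 2. The tangent plane has bounded height

Put $\hat x=(x,\tilde s)\in X\times G$. The closures of the sets
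$$\{\hat x:h_{K_X}(x)>\varepsilon h(x)+c\},\qquad c=1,2,\dots,$$
decrease, so they are eventually constant. If the limit does not dominate $X$, the theorem holds. Otherwise let $Y$ be an irreducible component of the limit that dominates $X$. We obtain a contradiction by proving $h_{K_X}(x)\le\varepsilon h(x)+O(1)$ whenever $\hat x$ lies in a suitable dense open subset of $Y$. We call such $x$ *general*, and shrink the open subset finitely many times.

Let $W$ be the closure of the image of $Y$ in $G$. Points $\tilde s$ are dense in $W$. The projection $q:Y\to W$ is generically finite, because $Y\subset X\times_AG$ dominates $X$ and $f$ is generically finite onto its image.

By generic smoothness, for general $x$ the space $T_{\hat x}Y$ maps isomorphically to $T_{\tilde s}W$ and onto $T_xX$, and $df$ is injective at $x$. Hence $dp(T_{\tilde s}W)=df(T_xX)$. Lemma 3 gives vectors
$$v_1,\dots,v_d\in T_{\tilde s}W$$
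with coordinates of bounded degree, such that the $dp(v_i)$ form a basis of $df(T_xX)$. By (1),
$$h_{\mathbb P}\big(df(T_xX)\big)=O(1).\tag{5}$$

### Step 3. Ramification of $f$ gives ramification of $q$

Let $\mathcal W$ be the closure of $W$ in $\mathcal G$. Let $\mathcal Y$ be the normalization of the closure of $Y$ in $\mathcal X_S\times_S\mathcal G$. These are $k$-varieties of the same dimension $e$. For general $x$, the point $\hat x$ extends to a section $y:S\to\mathcal Y$.

Write $q:\mathcal Y\to\mathcal G$ for the projection. Let $\mathcal C\subsetneq\mathcal Y$ be the closed set where $\mathcal Y$ is singular or $dq$ is not injective. We claim that, for general $x$ and all but $O(1)$ points $b$,
$$x(b)\in\mathcal R\ \Longrightarrow\ y(b)\in\mathcal C.\tag{6}$$

Discard the points outside $S$, the poles of the coordinates of the $v_i$, and the zeros of one nonzero $d\times d$ minor of the $dp(v_i)$. These are $O(1)$ points. Let $b$ be any other point, and suppose $y(b)\notin\mathcal C$.

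Near $b$, the map $dq$ embeds $y^*T_{\mathcal Y}$ as a subbundle of $\tilde s^*T_{\mathcal G}$. The $v_i$ are regular at $b$ and lie generically in this subbundle. So they lift to vectors at $y(b)$ tangent to the fibre over $b$. Projecting to $\mathcal X$ gives tangent vectors to $\mathcal X_b$ at $x(b)$, whose images under $df$ are the independent vectors $dp(v_i)(b)$. Thus $x(b)\notin\mathcal R$, which proves (6).

### Step 4. Ramification of $q$ is met only in codimension two

We construct a closed $\mathcal Z\subset\mathcal W$ of codimension at least $2$ such that, for general $x$ and all $b\in S$,
$$y(b)\in\mathcal C\ \Longrightarrow\ \tilde s(b)\in\mathcal Z.\tag{7}$$
Let $C$ be an irreducible component of $\mathcal C$, and let $E$ be the closure of $q(C)$. If $\dim E\le e-2$, include $E$ in $\mathcal Z$. Otherwise $\dim C=\dim E=e-1$, and there are two cases.

*The ideal of $E$ is $\delta$-stable.* For general $x$ the integral curve $\tilde s$ is not contained in $E$. So it misses $E$, and $y$ misses $C$.

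*The ideal of $E$ is not $\delta$-stable.* Then there is a dense open $C^\circ\subset C$ such that, at every $z\in C^\circ$:

- $\mathcal Y$ is smooth at $z$ (by normality);
- $E$ is smooth at $q(z)$, and $dq(T_zC)=T_{q(z)}E$;
- $\delta(q(z))\notin T_{q(z)}E$.

Since $dq$ is not injective at $z$, its image is exactly $T_{q(z)}E$. But if $y(b)=z$, then $\delta(q(z))=d\tilde s(\partial)=dq(dy(\partial))$ lies in that image. Hence $y$ misses $C^\circ$. Include in $\mathcal Z$ the closure of $q(C\setminus C^\circ)$, which has dimension at most $e-2$. This proves (7).

### Step 5. Counting

The vector field $\delta$ restricts to $\mathcal W$, because integral curves are dense in $\mathcal W$. Cover $\mathcal W$ by finitely many affine varieties $V=\mathcal W\cap p^{-1}(\mathcal U)$, with $\mathcal U\subset\mathcal A_S$ affine open, and embed each $V$ in an affine space.

The coordinates of $\tilde s$ in $V$ are fixed polynomials over $K$ in the affine coordinates of $s=f(x)$ and their derivatives. By (1), they have degree $O(h(x))$. Given $L$, apply Lemma 4 to each pair $(V,\mathcal Z\cap V)$. For general $x$, none of the resulting polynomials vanishes identically on $\tilde s$. So
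$$\#\{b\in S:\tilde s(b)\in\mathcal Z\}\le c_0\,h(x)/L,$$
with $c_0$ independent of $L$. Together with (4)–(7), this gives
$$h_{K_X}(x)\le\frac{Mc_0}{L}\,h(x)+O(1)$$
for general $x$. Taking $L\ge Mc_0/\varepsilon$ completes the proof. ∎

## 5. Proof of Theorem A

**Corollary.** *In Theorem B, if $X$ is of general type, then $h$ is bounded on $X(K)$ outside a proper closed subset.*

*Proof.* Since $K_X$ is big, there is $m\ge1$ with $h\le m\,h_{K_X}+O(1)$ outside a proper closed subset. Take $\varepsilon=1/(2m)$. ∎

Now assume the hypotheses of Theorem A. Replace $k$ by $\overline k$ and $K$ by the compositum $K'\overline k$, and base change $X$, $\mathrm{Sp}(X)$ and $A$. It does not matter if $X$ becomes reducible. The $K/k$-trace of $A$ is $0$. If $K=k$, then $A=0$ and there is nothing to prove. So let $t_1,\dots,t_r$, with $r\ge1$, be a transcendence basis of $K/k$.

Suppose $(X\setminus\mathrm{Sp}(X))(K)$ is infinite, and let $Z$ be a positive-dimensional irreducible component of its closure. Its $K$-points are dense, so $Z$ is geometrically integral. Since $Z\not\subset\mathrm{Sp}(X)$, it is not covered by non-constant images of abelian varieties. By Kawamata's theorem, $Z$ is of general type. Let $Z'\to Z$ be a projective resolution. Then $Z'(K)$ is dense in $Z'_{\overline K}$.

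Let $k_i$ be the algebraic closure of $k(t_j:j\ne i)$ in $\overline K$, and put $K_i=Kk_i$. This is the function field of a curve over $k_i$. Fix an embedding $A\subset\mathbb P^N_K$, and let $h_i$ be the standard height on $\mathbb P^N(K_i)$. Apply the corollary to $Z'_{K_i}\to A_{K_i}$ for each $i$, and discard the $r$ exceptional subsets. The remaining points of $Z'(K)$ are dense. Their image is an infinite set $\Sigma\subset A(K)$ on which every $h_i$ is bounded.

Let $V$ be the normalization of $(\mathbb P^1)^r$ in $K$, using the coordinates $t_i$. Let $H_i$ be the pull-back of $\mathcal O(1)$ from the $i$-th factor, so that $H=\sum H_i$ is ample. For $a=[a_0:\dots:a_N]\in\mathbb P^N(K)$, put $D_a=-\min_{a_j\ne0}\mathrm{div}(a_j)$. Since $H_i^2=0$, the height of $a$ with respect to $(V,H)$ is
$$D_a\cdot H^{r-1}=(r-1)!\sum_{i=1}^r D_a\cdot\prod_{j\ne i}H_j.$$
The $i$-th summand is the degree of $D_a$ on the generic fibre of the projection $V\to(\mathbb P^1)^{r-1}$ that omits $t_i$. It is therefore a fixed multiple of $h_i(a)$.

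So $\Sigma$ has bounded height with respect to $(V,H)$. The trace is zero, so $\Sigma$ is finite by the Lang–Néron theorem. This contradiction proves Theorem A. ∎
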